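\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\tri}{\mathcal T}
\newcommand{\s}{\mathfrak s}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\LST}{LST}

\begin{document}

\title{Minimal triangulations of almost all Dehn fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that almost every Dehn filling of an orientable, one-cusped hyperbolic 3--manifold $N$ has a minimal triangulation made up of a layered solid torus and a triangulation of $N$ that depends only on the approximate direction of the slope. The complexity of such a filling is therefore the sum of the partial quotients of its slope plus a locally constant function. The proof bounds the number of tetrahedra by an average of Heegaard Floer correction terms, and describes the case of near equality.
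\end{abstract}

\section{Introduction}

The \emph{complexity} $c(M)$ of a closed 3--manifold is the least number of tetrahedra in a (possibly singular) triangulation of $M$. Small triangulations are easy to construct, but there are few methods for proving that one is minimal. Luo and Tillmann \cite{LT} single out the closed hyperbolic manifolds, for which no infinite family of minimal triangulations was known.

The natural candidates come from Dehn filling. One triangulates a manifold $N$ with torus boundary and attaches a layered solid torus. This gives $c(N(p/q))\le S(p/q)+O(1)$, where $S(p/q)$ is the sum of the partial quotients in the continued fraction of $|p/q|$. Bounds of this form were developed by Martelli and Petronio \cite{MP}, and Fominykh's bound for the figure eight knot is sharp up to complexity 12 \cite{Fo}. In the other direction, Jaco, Rubinstein, Spreer and Tillmann \cite{JRST} determine the complexity up to an additive constant for certain infinite families of fillings with non-trivial $\Z_2$--homology. Lackenby and Purcell \cite{LP} determine it for fibred hyperbolic manifolds up to a factor depending on the genus of the fibre.

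This paper shows that the layered construction is exactly optimal for almost all fillings of every one-cusped hyperbolic manifold. Let $N$ be a compact, orientable 3--manifold whose boundary is a torus and whose interior is hyperbolic of finite volume. Choose a basis $\mu,\lambda$ of $H_1(\partial N)$ such that $\lambda$ has finite order in $H_1(N)$, and write $p/q$ for the slope $p\mu+q\lambda$, where $p>0$. Densities of sets of slopes are taken with respect to $\max(p,|q|)$. We deduce the following from Theorem~\ref{thm:local}, which is proved in Section~\ref{sec:fillings}.

\begin{thm}\label{thm:main}
There are an open set $U\subset\R$ containing all irrational numbers, and a locally constant function $\tau\colon U\to\Z$, such that
\[
c(N(p/q))=S(p/q)+\tau(p/q)
\]
for a set of slopes of density one. This set includes all $p/q\in U$ with $p$ prime. For these slopes, a minimal triangulation is obtained by attaching a layered solid torus to a triangulation of $N$, and the latter can be chosen to be locally constant on $U$.
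\end{thm}

In particular, every such $N$ gives rise to infinite families of minimal triangulations of closed hyperbolic 3--manifolds. For each $\varepsilon>0$, finitely many triangulations of $N$ account for a set of fillings of density at least $1-\varepsilon$. The last step of the proof uses compactness, so we do not compute $U$ or $\tau$ for a given $N$. The condition on the slopes is explicit (Definition~\ref{def:good}), and we do not know whether it can be removed.

The main tool is introduced in Section~\ref{sec:knots}. A homomorphism $H_1(M)\to\Z_P$, with $P$ prime, and a spanning tree of the dual graph together determine a knot with a rational Seifert surface. A theorem of Ni and Wu \cite{NW} bounds the genus of this surface from below by correction terms. In Section~\ref{sec:trees}, we choose the trees and average over the multiples of the homomorphism. Each tetrahedron then contributes at most $1/6$, and near equality forces the dual graph to have almost as many edge-disjoint cycles as vertices (Theorem~\ref{thm:inequality}). Triangulations with this property are described in Section~\ref{sec:faces}, using the face-pair-reduced and face-generic conditions of \cite{LT}. Section~\ref{sec:floer} shows that near equality holds for the fillings in Theorem~\ref{thm:main}.

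The use of normal surfaces dual to cocycles, and of sums over cocycles, is due to Jaco, Rubinstein and Tillmann \cite{JRT,JRT2} for $\Z_2$--coefficients. The corresponding surfaces for other coefficients go back to Turaev \cite{Tu}, and have been applied to complexity by Hobkirk \cite{Ho} and by Hobkirk and Spreer \cite{HS}. The analysis of double edges in dual graphs follows Burton \cite{Bu}, and the lattice argument in Section~\ref{sec:floer} uses an idea of Greene \cite{Gr}.

\section{Faces and cycles in minimal triangulations}\label{sec:faces}

\subsection{Minimal triangulations}\label{subsec:minimal}

Throughout, $M$ is a closed, oriented, irreducible 3--manifold with $n=c(M)\ge4$, and $\tri$ is a minimal triangulation of $M$. Its \emph{dual graph} $G$ has a vertex for each tetrahedron and an edge for each face. Loops and double edges count as cycles, and $\nu(G)$ is the largest number of edge-disjoint cycles in $G$. We use the following facts.

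\begin{enumerate}
\item The triangulation has one vertex, and hence $n+1$ edges and $2n$ faces \cite{JR}.
\item No edge has degree one or two. Each edge of degree three is the interior edge of a two-tetrahedron layered solid torus $\LST(1,3,4)$ in $\tri$ \cite[\S3]{JRT}. In this solid torus, one boundary edge has degree five and generates homology, and the interior edge represents twice the generator. Since $n\ge4$, distinct subcomplexes of this kind have no tetrahedron in common.
\item Every face is a triangle or a M\"obius band, and no two faces have the same cyclic word of oriented edges as their boundary. This holds because $\tri$ is face-generic and face-pair-reduced \cite[\S2]{LT}.
\end{enumerate}

\begin{lem}\label{lem:torus}
If two distinct oriented faces form a 2--cycle, then their union is an embedded torus with three distinct edges.
\end{lem}

\begin{proof}
By (3), there is no cancellation in the boundary of a face. After reversing one of the faces, the boundary words are therefore $abc$ and either $abc$ or $acb$. The first case is excluded by (3), and the two cases coincide unless $a,b,c$ are distinct.
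\end{proof}

We call such a surface a \emph{two-face torus}.

\subsection{Layered solid tori}

The one-vertex triangulations of a torus correspond to the triangles of the Farey tessellation. These are the nodes of a trivalent tree, and layering a tetrahedron on the torus moves one step in the tree. Suppose the shortest path from the triangle $\delta$ to a triangle with vertex $\alpha$ contains $j\ge3$ triangles, and put $\ell(\delta,\alpha)=j-2$. There is a layered solid torus with boundary $\delta$, meridian $\alpha$ and $\ell(\delta,\alpha)$ tetrahedra \cite{JR2}. If $\delta=(0,\pm1,\infty)$, with the sign of $\alpha$, then $j=S(\alpha)$.

By the \emph{Farey distance} between two slopes we mean their distance in the 1--skeleton of the tessellation.

\subsection{Dual graphs with many cycles}

A \emph{marked manifold} is a compact, orientable 3--manifold whose boundary consists of tori, each with a chosen slope.

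\begin{pro}\label{pro:chains}
For each $C$ there is a finite set of marked manifolds with the following property. Suppose $M$ is hyperbolic, $\nu(G)\ge n-C$, and at most $C$ faces have all their edges null-homotopic. Then $M$ is a Dehn filling of a member of this set, and for each filling solid torus either
\begin{enumerate}
\item[(a)] it is isotopic to a subcomplex bounded by a two-face torus, and the marked slope is an edge of that torus; or
\item[(b)] its meridian meets the marked slope once.
\end{enumerate}
\end{pro}

\begin{proof}
In this proof, \emph{bounded} means bounded in terms of $C$. Since $G$ is 4--regular, its edges can be partitioned into at least $n-C$ cycles. Each tetrahedron lies on two of them. Let $\Gamma$ be the graph with a node for each cycle and an arc for each tetrahedron. Then $\Gamma$ is connected and $b_1(\Gamma)\le C+1$. In a tetrahedron, call the edge between two faces on the same cycle a \emph{diagonal}. There are two diagonals, and the remaining four edges bound a twisted square.

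Let $\Gamma_0$ be a connected, induced subgraph of $\Gamma$ with $n_0$ arcs, other than a single leaf. Suppose that the $L$ arcs leaving $\Gamma_0$ are bridges. The tetrahedron of such a bridge and all tetrahedra beyond it form a \emph{branch}, which is bounded by a two-face torus. By Euler characteristic, a branch with $k$ tetrahedra has $k-1$ interior edges. So exactly $n_0+1+L$ edges of $\tri$ lie in the faces on the cycles of $\Gamma_0$.

Call a node \emph{special} if its degree in $\Gamma_0$ is not two. If there is no such node, choose one node to be special. The two boundary faces of a branch have the same edges, so the faces of a node of degree $j$ in $\Gamma_0$ contain at most $3\max(j,1)$ edges. Now take one of the $n_0+1+L$ edges that meets no special node, and walk around it. When the walk enters a branch through one boundary face, it leaves through the other. Ignoring these excursions, the walk moves along a path in $\Gamma_0$ and reverses direction exactly at diagonals. It therefore contains at least two of the $2n_0$ diagonals. Hence
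\begin{equation}\label{eq:branches}
1+L\le 3\sum_{\text{special nodes}}\max(j,1).
\end{equation}

We use this count three times. If $\Gamma$ is not a tree, first take $\Gamma_0$ to be its core, obtained by repeatedly deleting leaves. Then \eqref{eq:branches} shows that boundedly many arcs leave the core. Next take $\Gamma_0$ to be a single node outside the core; this shows that its degree in $\Gamma$ is at most two. So $\Gamma$ is a subdivision of a bounded graph. Finally take $\Gamma_0=\Gamma$. There are $n+1$ edges and $2n$ diagonals. So all but boundedly many diagonals belong to edges that meet no special node and contain exactly two diagonals.

A node of degree two is a \emph{link}: two faces of a tetrahedron $\sigma$ are glued to two faces of a tetrahedron $\sigma'$. Suppose one of the two gluings takes diagonal to diagonal. If the resulting edge meets no special node and contains no further diagonal, then it has degree two, which is impossible. So at all but boundedly many links, both gluings take the diagonal of $\sigma'$ to a side of the twisted square of $\sigma$. If these two sides were adjacent, then orientability would make a face of $\sigma$ a cone or a dunce hat. They are therefore opposite. The two faces of the link then form an annulus, on whose two sides $\sigma$ and $\sigma'$ are layered.

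These layered links form boundedly many runs. If two consecutive links of a run identify different pairs of sides of the twisted square between them, then they are two-face tori, and so is every link of the run. Otherwise all annuli in the run have the same boundary edges, and each tetrahedron between them performs a Dehn twist.

Leave alone the runs of tori that lie in balls; by hypothesis, their total length is bounded. In each other run, delete the tetrahedra between the first and last links, and identify these links simplicially, fixing the boundary in the case of annuli. This amounts to cutting $M$ along a torus or annulus and regluing, and it results in one of finitely many triangulations. The tori do not cross, since the two faces of each belong to a common tetrahedron, and so they can be made disjoint. Thus $M$ is obtained from one of finitely many closed manifolds by regluing along specified disjoint tori and by $1/k$--surgeries on specified framed curves, namely the cores of the annuli.

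Each of the tori bounds a solid torus in $M$, since $M$ is hyperbolic and the torus does not lie in a ball. Orient each edge of the tree dual to the tori towards the solid torus, and choose a source. The corresponding piece of $M$ has only solid tori in its complement. Removing the framed curves from this piece gives the required marked manifold.
\end{proof}

\section{Knots in labelled triangulations}\label{sec:knots}

\subsection{Correction terms}

We use Heegaard Floer homology over $\Z_2$, and identify $H^2(M)$ with $H_1(M)$. If $\s$ is a torsion $\mathrm{Spin}^c$ structure, then $HF^\infty(M,\s)\ne0$. This follows from the computation with twisted coefficients in \cite[Theorem 10.12]{OS1} and Nakayama's lemma. Let $d(\s)$ be the largest grading of a non-torsion element of $HF^-(M,\s)$. For rational homology spheres this is the usual correction term, up to a universal shift. A cycle realising $d(\s)$ is not divisible by $U$, so $d(\s)$ is the grading of some generator in any admissible Heegaard diagram.

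By Lee and Lipshitz \cite[\S2.3]{LL}, if a rational domain $D$ connects generators $\mathbf x$ and $\mathbf y$ in torsion $\mathrm{Spin}^c$ structures, then
\begin{equation}\label{eq:LL}
\gr(\mathbf x)-\gr(\mathbf y)=e(D)+n_{\mathbf x}(D)+n_{\mathbf y}(D)-2n_z(D).
\end{equation}
Here $e$ is the Euler measure, $z$ is the basepoint, and $n_\bullet$ denotes average local multiplicity.

For a torsion class $x\in H_1(M)$, put
\[
\Delta(x)=\max_{\s\text{ torsion}}\big(d(\s+x)-d(\s)\big).
\]
Since $d$ is invariant under conjugation, the minimum of the same expression is $-\Delta(x)$. In particular, $\Delta(-x)=\Delta(x)$.

\begin{thm}[Ni--Wu]\label{thm:NW}
Let $K\subset M$ be a knot, and let $F$ be a connected, oriented, properly embedded surface in its exterior. Suppose $\partial F$ consists of coherently oriented curves that meet the meridian $m>0$ times in total. Then $\Delta([K])\le1-\chi(F)/m$.
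\end{thm}

\begin{proof}
For rational homology spheres this is \cite[Theorem 1.1]{NW}. Their argument extends as follows. In a doubly pointed diagram for $K$, generators in torsion $\mathrm{Spin}^c$ structures have two gradings, $\gr_w$ and $\gr_z$. By \eqref{eq:LL}, the difference $\gr_w-\gr_z$ is twice the Alexander grading defined by $F$, up to a constant (see \cite[\S2.4]{NW}). The knot complex over $\Z_2[U,V]$ is homotopy equivalent to a free complex on a basis of $\widehat{HFK}$. On this basis, the Alexander grading lies in an interval of length $1-\chi(F)/m$, by the adjunction inequality for sutured manifolds \cite[\S7]{FJR}.

Setting $V=1$ gives $CF^-(M,\s)$, and setting $U=1$ gives $CF^-(M,\s+[K])$. Lift a non-torsion class of grading $d(\s)$ to a bihomogeneous cycle that is not divisible by $V$. This cycle contains a term $U^j\mathbf y$, with $\mathbf y$ in the basis. It is non-zero in homology after inverting $U$ and $V$, so it is also non-torsion when $U=1$. Hence $\gr_w(\mathbf y)\ge d(\s)$ and $d(\s+[K])\ge\gr_z(\mathbf y)$. Together with the symmetric argument, this places $d(\s)-d(\s+[K])$ between the extreme values of $\gr_w-\gr_z$ on the basis, for every $\s$. So $2\Delta([K])\le2(1-\chi(F)/m)$.
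\end{proof}

\subsection{Labels and ribbons}

Let $P$ be an odd prime and $\varphi\colon H_1(M)\to\Z_P\subset\R/\Z$ be a homomorphism. Denote by $x_\varphi\in H_1(M)$ the class dual to the Bockstein of $\varphi$. Since each edge of $\tri$ is a loop, we can label the corners of each tetrahedron with elements of $\Z_P$, so that the difference along each edge is its value under $\varphi$. The labels in a tetrahedron are unique up to translation.

For an edge, face or tetrahedron $\sigma$, let $s(\sigma)$ be the measure of the set of $\theta\in\R/\Z$ such that all labels of $\sigma$ lie in $(\theta,\theta+\frac12)$. We call $\sigma$ \emph{pierced} if $s(\sigma)=0$. Otherwise its labels span an arc $I(\sigma)$ of length $\frac12-s(\sigma)$. Writing $\|\cdot\|$ for the distance to $0$ in $\R/\Z$, an edge $e$ and a face $f$ satisfy
\begin{equation}\label{eq:s}
s(e)=\tfrac12-\|\varphi(e)\|,\qquad s(f)=\tfrac12-\tfrac12\sum_{e\subset f}\|\varphi(e)\|.
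\end{equation}
No edge is pierced, and a pierced tetrahedron has exactly two pierced faces. Every tetrahedron $\sigma$ has at least two faces with $s(f)=s(\sigma)$.

\begin{pro}\label{pro:ribbon}
For every spanning tree $\Theta$ of $G$,
\begin{equation}\label{eq:ribbon}
\Delta(x_\varphi)\le\frac12+\Big(\sum_e s(e)-\sum_f s(f)+\sum_\sigma s(\sigma)\Big)+2\Big(\sum_{f\in\Theta}s(f)-\sum_\sigma s(\sigma)\Big),
\end{equation}
where $e$, $f$ and $\sigma$ run over the edges, faces and tetrahedra.
\end{pro}

\begin{proof}
Map each tetrahedron affinely to $\mathbb C$, sending a corner with label $\theta$ to $e^{2\pi i\theta}$. This defines a section of the flat line bundle with holonomy $\varphi$. Its zero set is a possibly empty link $K_0$ representing $\pm x_\varphi$, which passes once through each pierced face and tetrahedron. Outside $K_0$, the argument of the section gives a \emph{phase} in $\R/\Z$, defined up to $\Z_P$. Let $F_0$ be the surface on which the phase is an odd multiple of $1/2P$. It has $P$ sheets along $K_0$.

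The surface $F_0$ meets an unpierced simplex in $P(\frac12-s)$ points, arcs or discs. The pierced faces and tetrahedra are equal in number, and their contributions to $\chi(F_0)$ cancel. Since there are $n+1$ edges, $2n$ faces and $n$ tetrahedra,
\[
1-\frac{\chi(F_0)}P=\frac12+\sum_e s(e)-\sum_f s(f)+\sum_\sigma s(\sigma).
\]

We now turn $K_0$ into a knot. Let $\Theta'\subset\Theta$ be a minimal set of faces which, together with the pierced faces, connects $G$. We construct a ribbon surface $R$ with one disc in each unpierced tetrahedron and one band through each face of $\Theta'$. The bands end on the discs or on arcs of $K_0$.

In each $f\in\Theta'$, choose an arc transverse to the phase that crosses every arc of $F_0\cap f$. In each unpierced tetrahedron, choose a transverse arc that crosses every disc of $F_0$. The level sets of the phase in a tetrahedron are convex polygons. Use straight segments in these polygons to join the arcs on the faces to the interior arc or, if the tetrahedron is pierced, to the midpoint of its arc of $K_0$. The resulting strips are disjoint except at their common ends. Thicken them, separating their ends along $K_0$. This gives a neighbourhood $R\times[-1,1]$, pinched along $K_0$, on whose fibres the phase is monotone. The fibres meet exactly the levels of $F_0$ in $I(\sigma)$ over the disc of $\sigma$, and those in $I(f)$ over the band of $f$. If one of these intervals is a point, then the corresponding disc or band simply misses $F_0$.

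On each fibre, replace the phase by one that joins the same end values the other way round the circle, and collapse the fibres over $\partial R$ to points. The new phase winds once around the free part of $\partial R$. It winds zero times around the arcs $R\cap K_0$, where the sheets join up in pairs. We obtain an embedded, oriented surface $F$ with $P$ coherent sheets along the cycle $K=K_0-\partial R$. This cycle is homologous to $K_0$. It is connected, because $\Theta'$ becomes a tree when the components of $K_0$ are contracted.

At each of the $P$ levels, we have removed from $F_0$ those discs and bands of $R$ whose interval contains the level, and we have inserted the others. Removing a disc changes the Euler characteristic by $-1$, and inserting one changes it by $+1$. For bands the signs are opposite. Hence
\[
\frac{\chi(F)-\chi(F_0)}P=2\sum_\sigma s(\sigma)-2\sum_{f\in\Theta'}s(f),
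\]
and so $1-\chi(F)/P$ is at most the right hand side of \eqref{eq:ribbon}.

A closed component of $F$ is an unchanged component of $F_0$. It meets some edge, and crosses each edge in only one direction. It is therefore non-separating, and so it is not a sphere. Discard the closed components, and apply Theorem~\ref{thm:NW} to a remaining component with the least value of $-\chi/m$.
\end{proof}

\subsection{Averages in one tetrahedron}

From now on $\varphi\ne0$, and $\E$ denotes the average of a quantity over the $P$ homomorphisms $k\varphi$. The \emph{width} of a simplex is its number of distinct labels under $\varphi$. An edge of width one is \emph{null}, and a tetrahedron of width four is \emph{wide}. The letter $\varepsilon$ denotes positive absolute constants.

Put $\omega(a)=\|a\|(1-\|a\|)$. For $0\ne a\in\Z_P$, the averages of $\|ka\|$, $\|ka\|^2$ and $\omega(ka)$ are $1-P^{-2}$ times $\frac14$, $\frac1{12}$ and $\frac16$ respectively. So by \eqref{eq:s}, a simplex of width one, two or three has $\E s=\frac12$, $\frac14$ or $\frac18$, up to $O(P^{-2})$.

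\begin{lem}\label{lem:averages}
If $P$ is sufficiently large and $\sigma$ is wide, then
\begin{enumerate}
\item any two faces $f_1,f_2$ of $\sigma$ satisfy $\E\big[2\min(s(f_1),s(f_2))-s(\sigma)\big]\le\frac16+O(P^{-2})$;
\item $\frac1{48}+\varepsilon\le\E s(\sigma)\le\frac5{48}-\varepsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $s_i=s(f_i)$, and let $e$ be the common edge. Let $a$ and $b$ be the values on the other two edges of $f_1$, oriented so that $e$ has value $a+b$. Inclusion--exclusion gives $s(\sigma)\ge s_1+s_2-s(e)$. Therefore
\begin{align*}
|s_1-s_2|+s(\sigma)&\ge(2s_1-s(e))_+=\big(\tfrac12-\|a\|-\|b\|\big)_+\\
&=\tfrac12-\omega(a)-\omega(b)-\tfrac12\|a+b\|^2-\tfrac12\|a-b\|^2.
\end{align*}
The last identity is checked separately for $\|a\|+\|b\|\le\frac12$ and $\|a\|+\|b\|\ge\frac12$. The average of the last line is at least $\frac1{12}$. Subtract this from $\E(s_1+s_2)=\frac14+O(P^{-2})$.

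(2) Let $u_i(\theta)=\pm1$ record whether the $i$th label lies in $(\theta,\theta+\frac12)$. Then $16s(\sigma)=\int\prod(1+u_i)\,d\theta$. The terms of odd degree integrate to zero, and $\int u_iu_j\,d\theta$ has average $O(P^{-2})$. It therefore suffices to show that $J=\int u_1u_2u_3u_4\,d\theta$ satisfies $\E|J|\le\frac23-\varepsilon$.

The doubled labels cut the circle into four arcs, and $|J|$ is the absolute value of the alternating sum of their lengths. So $|J|\le1-2(m_1+m_2)$, where $m_1\le\dots\le m_6$ are the distances between the doubled labels. Now
\[
m_1+m_2\ge\tfrac13-\sum_{i=1}^6(\tfrac16-m_i)_++\sum_{i=3}^6(\tfrac16-m_i)_+.
\]
The first sum has average $\frac16+O(P^{-1})$. By the pigeonhole principle, for a proportion at least $24^{-3}$ of the $k$, all doubled labels lie within $\frac1{24}$ of the first one. For these $k$, the second sum is at least $\frac13$. Hence $\E(m_1+m_2)\ge\frac16+\varepsilon$ for large $P$.
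\end{proof}

\section{Spanning trees and null edges}\label{sec:trees}

This section proves the following lower bound for complexity, together with a description of the case of near equality.

\begin{thm}\label{thm:inequality}
There is an absolute constant $P_0$ such that the following holds for all primes $P\ge P_0$. Let $\varphi\colon H_1(M)\to\Z_P$ be non-zero, and put
\[
n=c(M),\qquad r=\dim H_1(M;\Z_P),\qquad A=\frac1P\sum_{k=0}^{P-1}\Delta(kx_\varphi).
\]
\begin{enumerate}
\item We have $6A\le n+6r-3+O(n/P^2)$, with an absolute implied constant.
\item For each $B$ there is a $C$ such that if $r\le B$, $n\le BP^2$ and $n\le6A+B$, then $M$ has a minimal triangulation with $\nu(G)\ge n-C$ and with at most $C$ faces of width one.
\end{enumerate}
\end{thm}

Among the minimal triangulations of $M$, we choose $\tri$ to have the fewest null edges.

\subsection{Trees in the wide components}

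The faces of width three form a subgraph of $G$, whose components we call the \emph{wide components}. In this subgraph, wide tetrahedra have valence four and tetrahedra of width three have valence two. We suppress the latter, so that each wide component is a 4--regular graph or a circle. For each $k$, the function $s$ is constant along each of its edges.

\begin{lem}\label{lem:tree}
Let $H$ be a wide component with $m$ wide tetrahedra, and choose a root in the interior of an edge. For each $k$, there is a tree in $H$ containing the root and all vertices, such that
\[
\E\sum_\sigma\big(2s(f_\sigma)-s(\sigma)\big)\le\frac m6-\varepsilon\big(m+1-\nu(H)\big)+O(m/P^2).
\]
Here $\sigma$ runs over the wide tetrahedra of $H$, and $f_\sigma$ is the face of $\sigma$ leading towards the root.
\end{lem}

\begin{proof}
Call a vertex \emph{separating} if removing it disconnects $H$ as a space. Two of its faces then lead to each side. We first show that these two faces have the same value of $s$ for every $k$. Consider the abelian group generated by symbols $[a]$, $a\in\Z_P$, with relations $[0]=0$ and $[-a]=-[a]$. Assign to an oriented face the sum of the symbols of its three edge values. The sum over the boundary of any tetrahedron is zero, and faces of width at most two give zero. Summing over the tetrahedra on one side shows that our two faces have opposite symbols. There is no cancellation in the symbol of a face of width three. So the two faces have the same edge values up to sign, and \eqref{eq:s} applies.

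Split $H$ at a separating vertex $\sigma$, so that $\sigma$ becomes an interior point of an edge in each of two graphs, $H_1$ and $H_2$, where $H_1$ contains the root. The function $s$ is still constant along edges, and each separating vertex of $H_i$ is separating in $H$. So we may argue by induction, with $\sigma$ as the root of $H_2$. Combining trees for $H_1$ and $H_2$ adds one term $2s(f_\sigma)-s(\sigma)$. By Lemma~\ref{lem:averages}(1), its average is at most $\frac16+O(P^{-2})$. Moreover, $m+1=(m_1+1)+(m_2+1)$ and $\nu(H)\ge\nu(H_1)+\nu(H_2)$. The statement is trivial for a circle, so we may assume that $H$ has vertices and that none is separating.

By \cite{LEC}, $H$ then has an acyclic orientation whose only source and sink are the two ends of the edge containing the root. Count this edge as incoming at the source instead of at the sink, and let $j(\sigma)$ be the number of incoming edges at $\sigma$. Then $1\le j(\sigma)\le3$ and $\sum j(\sigma)=2m$. For each $k$, let $f_\sigma$ be an incoming edge with the least value of $s$. This defines a tree, and $s(f_\sigma)=s(\sigma)$ whenever $j(\sigma)=3$. By Lemma~\ref{lem:averages}, up to $O(P^{-2})$ the average of $2s(f_\sigma)-s(\sigma)$ is at most
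\[
\tfrac16+\tfrac1{16}-\varepsilon,\qquad\tfrac16,\qquad\tfrac16-\tfrac1{16}-\varepsilon
\]
for $j(\sigma)=1,2,3$ respectively. So the total is at most $m/6-\varepsilon t+O(m/P^2)$, where $t\ge2$ is the number of vertices with $j\ne2$.

Choose the orientation to maximise $t$, and order the vertices compatibly with it. If $j(\sigma)=2$, let $\sigma^+$ be the first vertex that receives an edge from $\sigma$. Suppose that also $j(\sigma^+)=2$. If only one edge joined $\sigma$ to $\sigma^+$, then reversing it would give another orientation of the same kind with larger $t$. So they are joined by a double edge. This gives at least $m-4t$ edge-disjoint cycles, whence $m+1-\nu(H)\le5t$.
\end{proof}

\subsection{The number of wide components}

Let $h$ be the number of wide components. Call a null edge \emph{exposed} if it lies in a tetrahedron of width three, and let $\kappa$ be the number of exposed edges. Let $\eta$ be the number of edges, minus the number of faces, plus the number of tetrahedra, of width one.

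Let $\Pi$ be the spine dual to $\tri$, and let $\Pi'$ be the union of the closed regions dual to non-null edges. The homomorphism $\varphi$ defines a 2--cycle on $\Pi'$ with non-zero coefficient in every region. In this subsection, homology has coefficients in $\Z_P$. Every subcomplex of $\Pi$ has $b_2\le r$. In particular, $\Pi'$ has at most $r$ components.

\begin{lem}\label{lem:components}
If $h\ge1$, then $h\le\min(\eta,\kappa)+2r-1$.
\end{lem}

\begin{proof}
Let $N_H$ be a regular neighbourhood in $\Pi'$ of the wide component $H$, and suppose it has $a_H$ boundary circles. Let $\widehat H$ be obtained by capping these with discs. We claim that $b_1(\widehat H)+b_2(\widehat H)\ge2$.

Indeed, $\varphi$ gives a 2--cycle on $\widehat H$ that vanishes in no region. Also, $\widehat H$ is a spine of an orientable 3--manifold, obtained by attaching 2--handles to a neighbourhood of $H$ in $M$. If $b_1=0$ and $b_2=1$, then by duality this manifold has exactly two boundary components, and either of them generates $H_2$. Along an edge of $H$, two of the three complementary sectors belong to the same boundary component. Every 2--cycle then vanishes on the sheet between them, which is a contradiction.

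Now let $Q$ be either $\Pi'$ or the complement in $\Pi$ of the open regions dual to exposed edges. Then $\chi(Q)$ is $1-\eta$ or $1-\kappa$ respectively, and $N_H$ is a regular neighbourhood of $H$ in $Q$. Suppose the closure of $Q\setminus\bigcup N_H$ has $t$ components. Each carries a non-zero part of the cycle given by $\varphi$. Rescaling these parts independently, and extending across the $N_H$, gives a $t$--dimensional space of 2--chains. Their boundaries lie in the span of the boundary circles in $\bigoplus H_1(H)$. Hence
\[
t\le r+\sum_H\big(a_H-b_2(\widehat H)\big).
\]
Collapsing each of the $t$ components to a point does not increase $b_1$. It results in the union of the $\widehat H$ with the centres of the discs identified among themselves, possibly together with isolated points. So
\[
b_1(Q)\ge\sum_Hb_1(\widehat H)+\sum_Ha_H-h-t+b_0(Q)\ge h-r+b_0(Q).
\]
Since $b_2(Q)\le r$, this gives $h\le2r-\chi(Q)$.
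\end{proof}

\subsection{Tetrahedra around null edges}

Call a null edge \emph{neutral} if it has degree four, and the tetrahedra around it are $\sigma,\sigma_1,\sigma,\sigma_2$ in this order, where $\sigma$ has width two and contains the edge as a pair of opposite edges, and $\sigma_1,\sigma_2$ have width three. These three tetrahedra contain no other null edge. The faces of $\sigma$ form two double edges of $G$, which lie in no wide component.

Let $n_4$ be the number of wide tetrahedra and $g$ be the number of neutral edges, and put $\rho=(9\kappa+\eta)/10$.

\begin{lem}\label{lem:null}
We have $n-n_4-\frac32(\eta+\rho)\ge\varepsilon(n-n_4-3g)$.
\end{lem}

\begin{proof}
Around a null edge, let $x,y,z,w$ count its incidences with tetrahedra whose labels have the patterns $aabc$, $aabb$, $aaab$ and $aaaa$ respectively. Summing over the null edges gives
\[
n-n_4=\sum\Big(x+\frac y2+\frac z3+\frac w6\Big),\qquad \eta=\sum\Big(1-\frac{z+w}6\Big).
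\]
So $120$ times the left hand side in the lemma is the sum of the \emph{charges}
\[
120x+60y+73z+53w-\begin{cases}198&\text{if }x=0,\\360&\text{if }x>0.\end{cases}
\]

Give the ends of the edge the label $0$, and read the labels of the other corners cyclically around it. Consecutive pairs $(b,c)$, $(b,b)$, $(0,b)$ and $(0,0)$, with $0,b,c$ distinct, are counted by $x,y,z,w$ respectively. Hence $z$ is even, and $z\ge2$ if $x=1$ or if both $x$ and $w$ are positive. It follows that an edge of degree at least four has positive charge, unless it has degree four and either $x=1$ or $x=y=2$.

In these two cases, some pair of opposite labels in the cyclic sequence is distinct. If the four tetrahedra were distinct, then a 4--4 move would replace the null edge by a non-null one, contrary to the choice of $\tri$. If $x=1$, then the sequence is $(0,0,b,c)$ or $(0,b,b,c)$ up to symmetry. The two tetrahedra with pattern $aaab$ are distinguished by the labels $b$ and $c$, so all four are distinct, and this case does not occur. If $x=y=2$, then the two tetrahedra of width three are distinct, since each has only one null edge. So the other two coincide, and the edge is neutral. Its charge is zero.

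A null edge of degree three lies in an $\LST(1,3,4)$, all of whose edges are null because $P$ is odd. Its charge is $-39$. Transfer to it a charge of $53$ from the edge that has degree five in this solid torus. After all transfers, a donor is charged as if $w\ge4$, so its charge is still positive.

Now every null edge that is not neutral has positive charge, and this is at least a fixed positive multiple of its degree. The $n-n_4-3g$ remaining tetrahedra each contain such an edge.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inequality}]
If $h=0$, then no face is pierced. So $x_\varphi=0$ and $A=0$, and both statements are trivial. Assume that $h\ge1$. We average \eqref{eq:ribbon} over the $k\varphi$, omitting errors of size $O(n/P^2)$.

There are $2n_4$ more faces than tetrahedra of width three. So the first bracket in \eqref{eq:ribbon} has average
\[
\frac{1+\eta}4+\sum_{\sigma\text{ wide}}\E s(\sigma).
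\]

Root the spanning tree at the midpoint of the dual edge of a face $f_0$ of width three. Then the last term of \eqref{eq:ribbon} is $-2s(f_0)+\sum_\sigma\big(2s(f_\sigma)-2s(\sigma)\big)$, and $-2s(f_0)$ has average $-\frac14$. Grow the tree as follows. On reaching a wide component, add the tree of Lemma~\ref{lem:tree}, and attach the remaining tetrahedra of that component along its edges; these contribute zero. Otherwise, add a tetrahedron across a face of width two if possible, and across a face of width one if not.

A step of the last two kinds contributes zero unless the tetrahedron is wider than the face. A step from width two to width three enters a new wide component. This happens $h-1$ times, each with average $\frac14$. A step from width one to width two enters a new component of $\Pi'$. This happens at most $r-1$ times, each with average $\frac12$. Altogether,
\[
6A\le n_4+\tfrac32(\eta+h)+3r-\tfrac32-\varepsilon\Big(n_4+h-\sum_H\nu(H)\Big).
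\]
Using Lemma~\ref{lem:null}, we obtain
\[
n+6r-3-6A\ \ge\ \varepsilon\Big(n_4+h-\sum_H\nu(H)\Big)+\varepsilon(n-n_4-3g)+\tfrac32(\rho+2r-1-h).
\]
The first term on the right is non-negative because $\nu(H)\le b_1(H)$. The second is clearly non-negative, and so is the third by Lemma~\ref{lem:components}. This proves (1).

Under the hypotheses of (2), all three terms are bounded. The second bounds the number of tetrahedra containing a null edge that is not neutral. Hence it bounds the number of faces of width one, and shows that $\rho=g+O(1)$. The third then gives $h\ge g-O(1)$. Finally, the first gives
\[
\nu(G)\ge\sum_H\nu(H)+2g\ge n_4+3g-O(1)=n-O(1).\qedhere
\]
\end{proof}

\section{Correction terms of Dehn fillings}\label{sec:floer}

Write $|q|/p=[a_0;a_1,\dots,a_l]$, and let $1=p_0,p_1,\dots,p_l=p$ be the denominators of the convergents. Put $S_0(p/q)=a_1+\dots+a_l$, so that $S(p/q)=a_0+S_0(p/q)$.

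\begin{defn}[good slope]\label{def:good}
The slope $p/q$ is \emph{good} if there is a prime $P$ that divides $p$, divides none of $p_0,\dots,p_{l-1}$, and satisfies $P^2\ge S_0(p/q)$.
\end{defn}

Since $S_0(p/q)\le p$, every slope with $p$ prime is good.

\subsection{Lens spaces and solid tori}

\begin{lem}\label{lem:lens}
Let $p/q$ be good with prime $P$. The average of $\Delta$ over the subgroup of order $P$ in $H_1(L(p,q))$ is at least $\frac16(1-P^{-2})S_0(p/q)$.
\end{lem}

\begin{proof}
The lens space is the double branched cover of a two-bridge link whose standard alternating diagram has twist regions with $a_1,\dots,a_l$ crossings. Let $\Lambda\subset\Z^E$ be the lattice of integral flows on a Tait graph with edge set $E$, and let $\pi$ be the orthogonal projection to $\Lambda\otimes\R$. Then $\pi(\Z^E)=\Lambda^*$ and $H_1\cong\Lambda^*/\Lambda$. By \cite[Theorem 3.4]{OS2}, the $\mathrm{Spin}^c$ structures are the classes of characteristic covectors modulo $2\Lambda$. Up to a global sign and constant, $4d$ is the least squared length in the class.

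Represent a class $x$ by a flow $y\in\Lambda^*$. By the integrality theorem for flows, we may assume that all $|y_e|<1$. Let $v\in\{\pm1\}^E$ have the signs of $y$. As in \cite{Gr}, $\pi v$ is characteristic and is shortest in its class, since $|v+2u|\ge|v|$ for all $u\in\Lambda$. Therefore
\[
\Delta(x)\ge\tfrac14\big(|\pi v|^2-|\pi v-2y|^2\big)=v\cdot y-|y|^2=\sum_{e\in E}\omega(y_e).
\]

Modulo $\Z$, the vector $y$ is both a flow and a coboundary. The Tait graph is built by adding $a_j$ edges alternately in series and in parallel. So, for suitable orientations, $y$ has a constant value $y_j\in\R/\Z$ on the $j$th group of edges, and $y_{j+1}=a_jy_j+y_{j-1}$ with $y_0=0$. Thus $y_j=p_{j-1}y_1$, and $x\mapsto y_1$ is an injective homomorphism. If $x$ has order $P$, then so does every $y_j$. The result follows by averaging.
\end{proof}

Minimal layered solid tori were conjectured in \cite{JR2} to be minimal among all triangulations with the same boundary. We need this statement, and it follows from the above.

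\begin{cor}\label{cor:solid}
A one-vertex triangulation of a solid torus with boundary $\delta$ and meridian $\alpha$ has at least $\ell(\delta,\alpha)$ tetrahedra, whenever this number is defined.
\end{cor}

\begin{proof}
Suppose the triangulation has $m<\ell(\delta,\alpha)$ tetrahedra. The edges of $\delta$ meet $\alpha$ in $u$, $v$ and $u+v$ points, with $u$ and $v$ coprime. Continue the path from $\alpha$ beyond $\delta$, turning about the second edge. The new slopes meet $\alpha$ in $u+iv$ points. By Dirichlet's theorem, we can stop at a slope $\alpha'$ for which this number is an arbitrarily large prime $p$.

Attaching the layered solid torus with meridian $\alpha'$ gives a lens space $L(p,q)$. The whole path contains $S_0=S_0(p/q)=\ell(\delta,\alpha)+\ell(\delta,\alpha')+3$ triangles, so $c(L(p,q))\le S_0-4\le p$. On the other hand, Lemma~\ref{lem:lens} and Theorem~\ref{thm:inequality}(1), with $P=p$ and $r=1$, give $S_0\le c(L(p,q))+3+O(1/p)$. This is a contradiction for large $p$.
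\end{proof}

\subsection{Comparing a filling with a lens space}

Let $m$ be the order of $\lambda$ in $H_1(N)$. Intersection with a surface bounded by $m\lambda$ gives a homomorphism $\psi\colon H_1(N)\to\Z$ with $\psi(\mu)=m$ and $\psi(\lambda)=0$. Let $M=N(p/q)$, and let $P$ be a prime that divides $p$ but not the order of the torsion subgroup of $H_1(N)$. Then $\psi$ induces $\varphi\colon H_1(M)\to\Z_P$, and $\dim H_1(M;\Z_P)\le b_1(N)$.

The core $\gamma$ of the filling has order $pm$ in $H_1(M)$, and $p\gamma=\pm\lambda$. The unique subgroup of order $P$ in $H_1(M)$ is generated by $(mp/P)\gamma$. It is also generated by $x_\varphi$, because $\varphi$ is non-zero on the torsion class $\mu$ and so does not lift to $\Z$.

\begin{pro}\label{pro:compare}
For each compact interval $I\subset\R\setminus\{0\}$ there is a constant $C$ such that, for all good slopes $p/q\in I$ with sufficiently large prime $P$,
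\[
6\,\E\,\Delta(x_\varphi)\ge S(p/q)-C.
\]
\end{pro}

\begin{proof}
In this proof, \emph{bounded} means bounded in terms of $N$ and $I$. Fix a Heegaard diagram $(\Sigma,\mathbf a,\mathbf b)$ of $N$ with one more $\mathbf a$--curve than $\mathbf b$--curves. It contains a one-holed torus $Y$, disjoint from $\mathbf b$, which is a neighbourhood of curves representing $\mu$ and $\lambda$. Identify $Y$ with $\R^2/\Z^2$ minus a small disc at the origin, with $\mu$ horizontal and $\lambda$ vertical. The $\mathbf a$--curves meet $Y$ in horizontal and vertical arcs near the two coordinate circles. Adding a straight curve $\beta\subset Y$ in the class $p\mu+q\lambda$ gives a diagram of $M$. Place the basepoint outside $Y$.

Since $\psi(\beta)\ne0$, no periodic domain involves $\beta$. So winding the $\mathbf a$--curves once and for all makes all these diagrams weakly admissible. After a finger move near $Y$, we may also assume that each horizontal arc is joined to a vertical arc by a part of its $\mathbf a$--curve near $Y$. All regions in the interior of $Y$ are quadrilaterals. The other regions are bounded in number and have bounded Euler measure.

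There is a generator in a torsion $\mathrm{Spin}^c$ structure. Since peripheral classes are torsion in $H_1(M)$, we may assume that its point on $\beta$ lies on a vertical arc. Moving this point through the $p$ intersections of the arc with $\beta$ gives generators $\mathbf x_0,\dots,\mathbf x_{p-1}$, whose consecutive $\mathrm{Spin}^c$ structures differ by $\gamma$. The same points are the generators of the genus one diagram of $L=L(p,q)$ formed by $\beta$ and the vertical circle. Let $d_L(i)$ be their gradings in that diagram.

We first show that
\begin{equation}\label{eq:same}
\gr(\mathbf x_i)-\gr(\mathbf x_{i'})=d_L(i)-d_L(i')+O(1).
\end{equation}
Take a rational domain $D_L$ connecting the two points in the diagram of $L$, with multiplicity zero on one side of the vertical circle at the origin. Its multiplicity $t$ on the other side satisfies $|t|=|i-i'|/p<1$. Restrict $D_L$ to $Y$, and extend it by zero. Its boundary now contains $t$ times a fixed curve in the class $\lambda$, made up of the vertical arc and part of $\partial Y$. This curve is rationally homologous in $\Sigma$ to a combination of $\mathbf a$-- and $\mathbf b$--curves. So adding $t$ times a fixed 2--chain gives a rational domain connecting $\mathbf x_i$ and $\mathbf x_{i'}$. Its multiplicities differ boundedly from those of $D_L$ in $Y$, and are bounded in all regions that are not in the interior of $Y$. Now \eqref{eq:LL} gives \eqref{eq:same}.

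Next, suppose the torsion $\mathrm{Spin}^c$ structures of two generators differ by a multiple of $\lambda$. We show that their gradings differ by a bounded amount. Connect the generators by a 1--cycle consisting of an arc in each curve of the diagram, and add a multiple of $\beta$ so that the cycle is torsion in $H_1(N)$. Then $\psi$ vanishes on it, so its part along $\beta$ has bounded horizontal displacement. Since $p/q$ is bounded away from zero, this part has bounded length. After adding bounded rational multiples of the $\mathbf a$-- and $\mathbf b$--curves, the cycle therefore bounds a domain with bounded multiplicities. The assertion follows from \eqref{eq:LL}.

Each correction term of $M$ is the grading of a generator. It follows that, up to an additive constant independent of $i$,
\[
d(\s(\mathbf x_0)+i\gamma)=d_L(i\bmod p)+O(1)\qquad\text{for all }i\in\Z.
\]
Hence $\Delta(j\gamma)\ge\Delta_L(j)-O(1)$ for all $j$. Let $j$ run over the multiples of $mp/P$, and apply Lemma~\ref{lem:lens}. The result follows, because $S_0(p/q)\le P^2$ and $a_0$ is bounded.
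\end{proof}

\section{Minimal triangulations of Dehn fillings}\label{sec:fillings}

We can now state the precise form of the main result.

\begin{thm}\label{thm:local}
For every irrational number $\xi$, there are an open interval $I$ containing $\xi$ and a one-vertex triangulation $\tri_\xi$ of $N$ with the following property. For every good slope $\alpha\in I$, attaching the minimal layered solid torus with meridian $\alpha$ to $\tri_\xi$ gives a minimal triangulation of $N(\alpha)$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main} using Theorem~\ref{thm:local}]
After shrinking $I$, the number of tetrahedra in this triangulation is $S(\alpha)$ plus a constant. Good slopes are dense in $\R$, so the constants agree on overlapping intervals. This defines $\tau$ on the union $U$ of the intervals. Since $U$ is open and has full measure, the slopes in $U$ have density one.

It remains to show that all but $o(X^2)$ slopes with $p,|q|\le X$ are good. We may assume that $p\ge X/\log X$ and that $p$ has a prime factor $P\ge\log^3X$. By Yao and Knuth \cite{YK}, $\sum_{0<q<p}S_0(p/q)=O(p\log^2p)$. So we may also assume that $S_0(p/q)\le\log^3X$.

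Suppose that $P$ divides $p_j$ for some $0<j<l$. The remainders $r_j$ in the Euclidean algorithm satisfy
\[
p=p_jr_{j-1}+p_{j-1}r_j,\qquad p_{j-1}\le p_j,\qquad 0<r_j<r_{j-1}.
\]
So $P$ also divides $r_j$. The four numbers $p_{j-1},p_j,r_{j-1},r_j$ determine $p$, and leave at most two possibilities for $|q|$ modulo $p$. For given $P$, the number of such quadruples is at most
\[
\sum_{u\le X,\ P\mid u}\ \sum_{v\le X/u}\frac{uv}P=O\Big(\frac{X^2\log X}{P^2}\Big).
\]
Each quadruple accounts for $O(\log X)$ slopes. Summing over $P\ge\log^3X$ gives $O(X^2/\log X)$ slopes in total.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $c(N,\delta)$ be the least number of tetrahedra in a one-vertex triangulation of $N$ with boundary $\delta$. By layering, it changes by at most one along each edge of the tree of Farey triangles. Let $\delta_0,\delta_1,\dots$ be the ray from $\delta_0=(0,\pm1,\infty)$ to $\xi$, where the sign is that of $\xi$. Put $\tau_j=c(N,\delta_j)-j-2$. This sequence is non-increasing, and for each $j$,
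\begin{equation}\label{eq:upper}
c(N(\alpha))\le c(N,\delta_j)+\ell(\delta_j,\alpha)=S(\alpha)+\tau_j
\end{equation}
for all $\alpha$ sufficiently close to $\xi$.

\emph{Outline:} We first show that $\tau_j$ is eventually constant, and that the good fillings near $\xi$ satisfy the hypotheses of Proposition~\ref{pro:chains}. We then identify one of the resulting solid tori with the filling solid torus. Cutting along its boundary gives the reverse of \eqref{eq:upper}.

Let $\alpha_k$ be any sequence of good slopes converging to $\xi$. Then $S_0(\alpha_k)\to\infty$, so the associated primes tend to infinity. The Farey distance from $\lambda$ to $\alpha_k$ also tends to infinity. We may assume that all $N(\alpha_k)$ are hyperbolic, and we pass to subsequences without further mention.

\medskip
\emph{Claim 1: The sequence $\tau_j$ is eventually constant. Moreover, there are minimal triangulations $\tri_k$ of $N(\alpha_k)$ and a single marked manifold $X$ for which the conclusion of Proposition~\ref{pro:chains} holds.}

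By \eqref{eq:upper} and Proposition~\ref{pro:compare}, the hypotheses of Theorem~\ref{thm:inequality}(2) hold for $N(\alpha_k)$ with a constant $B$ independent of $k$. Part (1) of that theorem gives $c(N(\alpha_k))\ge S(\alpha_k)-O(1)$. So $\tau_j$ is bounded below, by \eqref{eq:upper}. Part (2) shows that Proposition~\ref{pro:chains} applies with a fixed $C$, since null-homotopic edges are null. This proves the claim. Denote the eventual value of $\tau_j$ by $\tau_\infty$.

\medskip
\emph{Claim 2: Suppose each $N(\alpha_k)$ is a Dehn filling $X_k$ of a fixed marked manifold $X$. Then there are a boundary torus of $X$ and homeomorphisms $X_k\to N(\alpha_k)$ that take its filling solid torus to that of $N(\alpha_k)$, and take its marked slope to slopes at bounded Farey distance from $\lambda$.}

We use induction on the numbers of boundary tori, prime summands and JSJ tori of $X$, ordered lexicographically. The manifold $X$ is not closed, since the $N(\alpha_k)$ have infinitely many volumes. If the slope on some boundary torus is constant, then we fill it and apply induction. So assume that the slopes on each boundary torus are pairwise distinct. If $X$ is reducible, then one of its summands fills to $S^3$ and can be discarded. So assume that $X$ is irreducible. It is not Seifert fibred, because its fillings are hyperbolic.

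Suppose $X$ is hyperbolic. By Thurston's Dehn filling theorem, for large $k$ the cores of the filling are the only closed geodesics in $X_k$ below a fixed length. The same holds for $N(\alpha_k)$. By Mostow rigidity, $X$ has one boundary torus, and there is an isometry $X_k\to N(\alpha_k)$ that induces a homeomorphism $X\to N$. There are only finitely many such homeomorphisms up to isotopy, and the claim follows.

Otherwise $X$ has a JSJ torus. For large $k$, its hyperbolic pieces remain hyperbolic after filling, and its Seifert fibred pieces remain Seifert fibred. As $X_k$ is atoroidal, some Seifert fibred piece $Q$ becomes a solid torus $Q_k$. Remove $Q$ from $X$, mark the new boundary torus with the fibre slope, and apply induction. If this selects an old boundary torus, then we are done. If it selects the new one, then the Farey distance between the meridian of $Q_k$ and the fibre tends to infinity. So $Q_k$ has an exceptional fibre of unbounded order, which must be the core of one of the filling solid tori $V_k\subset Q_k$. The closure of $Q_k\setminus V_k$ is a product of a torus and an interval, and it identifies the fibre slopes at its two ends. The marked slope on $\partial V_k$ is at a fixed Farey distance from the fibre, so $V_k$ has the required properties.

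\medskip
\emph{Claim 3: For large $k$ we have $c(N(\alpha_k))\ge S(\alpha_k)+\tau_\infty$.}

Apply Claim 2 to the manifold $X$ of Claim 1. The meridian of the selected solid torus is at unbounded Farey distance from the marked slope, so case (b) of Proposition~\ref{pro:chains} does not apply to it. Hence a two-face torus splits $\tri_k$ into a triangulation of $N$ and a triangulation of the solid torus with meridian $\alpha_k$. Their common boundary $\delta^k$ has a vertex at bounded Farey distance from $\lambda$. By Corollary~\ref{cor:solid},
\[
c(N(\alpha_k))\ge c(N,\delta^k)+\ell(\delta^k,\alpha_k).
\]
Since $\xi$ is irrational, the least Farey distance from $\lambda$ to a slope beyond the edge $\delta_j\cap\delta_{j+1}$ tends to infinity with $j$. So there is a fixed $j$ such that, for all large $k$, the path from $\delta^k$ to $\alpha_k$ passes through $\delta_j$. Layering along the first part of this path gives
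\[
c(N,\delta^k)+\ell(\delta^k,\alpha_k)\ge c(N,\delta_j)+\ell(\delta_j,\alpha_k)=S(\alpha_k)+\tau_j\ge S(\alpha_k)+\tau_\infty.
\]

\medskip
Finally, choose $J$ with $\tau_J=\tau_\infty$, and let $\tri_\xi$ realise $c(N,\delta_J)$. If no interval about $\xi$ had the stated property, then there would be good slopes $\alpha_k\to\xi$ with $c(N(\alpha_k))<S(\alpha_k)+\tau_\infty$ for all $k$. This contradicts Claim 3.
\end{proof}

\end{document}
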